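\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\SQ}{\operatorname{SQ}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\rect}{\operatorname{rect}}
\newcommand{\Resample}{\operatorname{Resample}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\aout}{\mathbf{a}_{\mathrm{out}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fnorm}[1]{\lVert #1\rVert_{\mathrm{F}}}

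\title{Optimal Classical Singular Value Transformation\\
from Sampling and Query Access}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many quantum machine learning algorithms apply a bounded polynomial to a matrix
of low stable rank. Their speedups are limited by the cost of doing the same
classically. To our knowledge, the best general classical algorithm is that of
Bakshi and Tang: for $\norm{A}=1$ and a bounded polynomial $p$ of degree $d$, it
describes a vector within $\eps\norm{b}$ of $p(A)b$ in
$\Ot(d^{11}\fnorm{A}^4/\eps^2)$ time, after linear-time pre-processing.

We solve the same problem in $O(d^4\fnorm{A}^4/\eps^2)$ time, with no
logarithmic factors. Given sampling and query access to the rows and columns of
$A$, no pre-processing is needed. In that model we prove a matching lower bound:
building any description of such a vector and reading one entry from it takes
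$\Omega(d^4\fnorm{A}^4/\eps^2)$ queries. The complexity is thus determined up to
a constant factor, jointly in all three parameters. We obtain faster algorithms
for recommendation systems, regression, consistent linear systems, and
Hamiltonian simulation.

The algorithm is an unbiased random version of a recurrence for Faber
polynomials. We split $p$ into two pieces and evaluate each with a recurrence
derived from a different subset of the complex plane.
\end{abstract}

\tableofcontents

\section{Introduction}

The quantum singular value transformation (QSVT)~\cite{gslw19} turns a circuit
encoding a matrix $A$ into one encoding $p(A)$, for a bounded polynomial $p$.
Quantum algorithms for regression, recommendation systems, and Hamiltonian
simulation arise from different choices of $p$. Let $\norm{A}=1$, write
$F=\fnorm{A}$, and let $d$ be the degree of $p$. When $A$ is classical data in a
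quantum-accessible memory, one use of the transformation costs $\Ot(dF)$, up to
a constant rescaling of $A$. Estimating an overlap of the output to error $\eps$
then costs $\Ot(dF/\eps)$; see the accounting in~\cite[Section~1.1]{bt24}.

Following Tang~\cite{tang19}, a line of work has shown that a classical
algorithm able to draw $\ell_2^2$ samples from the input also has a cost
independent of dimension. Chia, Gily\'en, Li, Lin, Tang, and
Wang~\cite{cglltw22} described an approximation to $p(A)b$ in
$\Ot(d^{22}F^6/\eps^6)$ time. Bakshi and Tang~\cite{bt24} lowered this to
$\Ot(d^{11}F^4/\eps^2)$, and noted that their techniques could not go below
$d^5$. Recently, Chakrabarti, Herman, Kim, and Ozgul~\cite{chko26} proved that
sampling from the output needs $\Omega(F^4/\log F)$ queries when the other
parameters are constant.

These results leave open the dependence on the degree. In applications the
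degree is a condition number, an inverse threshold, or an evolution time, and it
is where the largest apparent quantum speedup remains. We therefore ask:
\begin{center}
\emph{What is the classical complexity of singular value transformation\\
as a joint function of degree, Frobenius norm, and accuracy?}
\end{center}

\subsection{Results}

Our main result lowers the exponent of the degree from eleven to four.

\begin{theorem}[Classical singular value transformation, informal version of
Theorem~\ref{thm:main} and Corollary~\ref{cor:access}]\label{thm:intro}
Let $A\in\C^{n\times n}$ be Hermitian with $\norm{A}=1$ and $\fnorm{A}=F$, and
let $b\in\C^n$ and $0<\eps\le1$. Let $p$ have degree $d$, with $|p|\le1$ on
$[-1,1]$. After $O(\nnz(A)+\nnz(b))$ pre-processing, or given sampling and query
access to the input, we can find in time
\[
O\big(d^4F^4/\eps^2\big)
\]
a sparse vector $v$ such that, with probability at least $0.9$, the vector
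$y=p(0)b+Av$ has the following properties. It satisfies
$\norm{y-p(A)b}\le\eps\norm{b}$. An entry of $y$ can be computed in
$O(d^2F^2/\eps^2)$ time, and an $\ell_2^2$ sample from $y$ can be drawn in
$O(d^4F^4\norm{b}^2/(\eps^2\norm{y}^2))$ expected time.
\end{theorem}

The same bounds hold for rectangular $A$ and even or odd $p$
(Corollary~\ref{cor:rect}). Under sampling and query access, the running time
cannot be improved, whatever format is used to describe $y$.

\begin{theorem}[Matching lower bound, informal version of
Theorem~\ref{thm:lower}]\label{thm:intro-lower}
Let $d\ge2$ and $F\ge\sqrt2$, and let $\eps$ be smaller than an absolute
constant. With sampling and query access, building a description of a vector $y$
with $\norm{y-p(A)b}\le\eps\norm{b}$ and reading one requested entry of $y$
takes $\Omega(d^4F^4/\eps^2)$ queries in the worst case.
\end{theorem}

\paragraph{Comparison to QSVT.}
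Our running time is at most the fourth power of the quantum cost $dF/\eps$, and
it covers the cost of estimating an overlap. So the gap between the two bounds
is at most quartic in every regime of the parameters. Earlier results left room
for an eleventh-power gap in the degree.

\paragraph{Comparison to \cite{bt24}.}
The exponent of $d$ drops from $11$ to $4$ for constructing the description,
from $6$ to $2$ for reading an entry, and from $8$ to $4$ for sampling. The
exponents of $F$ and $\eps$ are unchanged, and the logarithmic factors
disappear. Bakshi and Tang also treat a rectangular matrix that has not been
pre-processed and can be sampled from one side only, in
$\Ot(d^{12}F^4/\eps^4)$ time. For that weaker access we obtain
$\Ot(d^8F^4/\eps^4)$ (Proposition~\ref{prop:one-sided}), which we do not claim
is optimal.

\paragraph{Comparison to \cite{ms25,chko26}.}
Mande and Shao~\cite{ms25} proved lower bounds quadratic in $F$, and
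\cite{chko26} reached $F^4/\log F$ at fixed condition number and accuracy. The
latter bound is for drawing one sample, and it separates quantum from classical
algorithms. Theorem~\ref{thm:intro-lower} is for reading one entry, and it is
tight in $d$, $F$, and $\eps$ together. Neither statement contains the other.
Like those bounds, ours does not apply to algorithms that may first read the
whole matrix for free.

\subsection{Applications to Quantum-Inspired Algorithms}

Standard polynomial approximations give the following consequences.

\begin{corollary}[Informal version of Corollary~\ref{cor:apps}]
Recommendation systems with threshold $\sigma$, regression with threshold
$1/\kappa$, and Hamiltonian simulation for time $t\ge1$ can be dequantized in
time $\Ot(F^4/(\sigma^4\eps^2))$, $\Ot(\kappa^4F^4/\eps^2)$, and
$\Ot(t^4F^4/\eps^2)$, respectively.
\end{corollary}

For the same guarantees, the main theorem of~\cite{bt24} gives $\sigma^{-11}$,
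$\kappa^{11}$, and $t^{11}$. We also improve on algorithms designed specifically
for consistent linear systems.

\begin{corollary}[Informal version of Corollary~\ref{cor:linsys}]
Suppose $\norm{A}=1$, $\norm{A^+}\le\kappa$, and $b$ is in the range of $A$. We
can describe a vector within $\eps\norm{A^+b}$ of $A^+b$ in
$\Ot(\kappa^4F^4/\eps^2)$ time.
\end{corollary}

\begin{remark}[Comparison to \cite{gst22,sm22,ckr25}]
Building on~\cite{gst22,sm22}, Chen et al.~\cite{ckr25} achieve this guarantee
in $\Ot(\kappa^6F^4/\eps^2)$ time, so we save a factor of $\kappa^2$. Their
description is shorter than ours by a factor of about $1/\eps^2$, and they do
not need to sample from $b$.
\end{remark}

\section{Technical Overview}

\begin{figure}[h]
\centering
\begin{tabular}{r|l}
Bakshi and Tang~\cite{bt24}, up to logarithms & $d^{11}F^4/\eps^2$\\
Unbiased resampling from all earlier steps & $d^{6}F^4/\eps^2$\\
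Splitting $p$ between two recurrences & $d^{4}F^4/\eps^2$\\ \hline
Lower bound & $d^{4}F^4/\eps^2$
\end{tabular}
\caption{The running time after each step of the argument.}
\end{figure}

Let $H$ be Hermitian with $\norm{H}\le1$ and $\fnorm{H}=F$, and let
$\norm{b}=1$.

\paragraph{Fresh samples at every step.}
The algorithm of~\cite{bt24} fixes one submatrix of the input and runs the
Clenshaw recurrence on sparsifications of it. The error of that submatrix is
repeated in every step. We fix no submatrix. To multiply an iterate $u$ by $H$,
we sample a new column index $j$ and store a one-sparse vector proportional to
$u_je_j$, which we call an \emph{atom}. The iterate is itself defined by earlier
atoms, so we estimate $u_j$ from a random selection of those. The errors then
form a martingale, and their variances add. The estimates of $u_j$ need only
constant accuracy on average, so $1/\eps^2$ enters the running time once.

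\paragraph{A recurrence for each planar set.}
Atoms approximate $Hu$ but not $u$. We therefore use recurrences in which every
earlier iterate is multiplied by $H$:
\[
u_k=c_kb+\sum_{r\ge1}g_rHu_{k-r}.
\]
We take the kernel $(g_r)$ from a conformal map onto the complement of a set
$K\supseteq[-1,1]$. Such a recurrence can evaluate any polynomial, and its
variance is controlled by the maximum of the polynomial on $K$.

Two numbers determine the cost. The first is $\Gamma=\sum_r|g_r|$: creating an
atom takes $O(\Gamma^2F^2)$ time. The second is $\Lambda$, the total squared
response of the recurrence to a unit perturbation: each of the $O(d)$ steps
needs $O(\Lambda F^2/\eps^2)$ atoms. The total is
$O(d\Lambda\Gamma^2F^4/\eps^2)$. The set $K=[-1,1]$ gives an unrolled Clenshaw
recurrence with $\Gamma=O(d)$ and $\Lambda=O(d^3)$, and hence $d^6$.

\paragraph{Splitting the polynomial.}
Enlarging $K$ can remove either of the two costs. Lengthening the interval moves
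its endpoints away from the spectrum, which gives $\Lambda=O(d)$. Attaching a
disk around the origin makes the kernel summable, which gives $\Gamma=O(1)$. In
both cases $d\Lambda\Gamma^2=O(d^4)$. The polynomial $p$ can be exponentially
large on either enlarged set. However, we show that $p=p_1+xp_2$ exactly, where
both pieces have degree $O(d)$, $p_1$ is bounded on the first set, and $p_2$ is
bounded on the second.

\paragraph{The lower bound.}
We take a scaled random sign matrix with about $d^2F^2$ rows and $d^2F^2/\eps^2$
columns. Its singular values cluster at a point of order $1/d$, where a
Chebyshev polynomial has slope of order $d$. A typical entry of an accurate
output then reveals a sum involving almost all of the signs, to within a
fraction of its standard deviation. This requires reading a constant fraction of
the matrix.

\section{Discussion}

\paragraph{Related techniques.}
Importance sampling by squared norms goes back to Frieze, Kannan, and
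Vempala~\cite{fkv04}. Iterations that sample both rows and columns and keep a
sparse dual vector were used for regression in~\cite{gst22,sm22,ckr25}. We take
two ideas from Bakshi and Tang~\cite{bt24}: running a Clenshaw-type recurrence
with independent unbiased sparsifications, and saving a factor of $1/\eps^2$ by
asking only constant accuracy of an inner sketch. Random sparsification of
iterates is also the basis of fast randomized iteration~\cite{lw17}. Faber
polynomials and iterations built from conformal maps are classical in numerical
linear algebra~\cite{env85,mn01}, where the set is usually chosen to enclose a
non-real spectrum. Here the spectrum is real, and we choose the set to control
the cost of sampling. Our hard instance hides information in signs of known
magnitude, so that sampling reveals nothing. The same device is used
in~\cite{chko26}.

\paragraph{Open problems.}
Our lower bound leaves open whether one overlap, or one approximate sample, can
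be obtained more cheaply than a description of the whole vector. We also do not
know whether $O(d^4F^4/\eps^2)$ time is possible with one-sided access. Finally,
our analysis assumes exact arithmetic, and we have not studied bit complexity.

\section{Preliminaries}

Arithmetic operations and draws of uniform random numbers have unit cost. The
notation $\Ot$ hides factors polylogarithmic in the displayed parameters. We
write $[z^k]\phi$ for the coefficient of $z^k$ in a power series $\phi$, $\D$
for the open unit disk, and $\norm{f}_K=\max_{\zeta\in K}|f(\zeta)|$.

\subsection{Linear Algebra}

We write $\norm{\cdot}$ for the Euclidean and operator norms, $A^\dagger$ for
the adjoint, and $A^+$ for the pseudoinverse. For $A\in\C^{m\times n}$, set
$p(A)=q(A^\dagger A)$ if $p(x)=q(x^2)$, and $p(A)=Aq(A^\dagger A)$ if
$p(x)=xq(x^2)$. The \emph{dilation} of $A$ is the Hermitian matrix
$H=\big(\begin{smallmatrix}0&A\\A^\dagger&0\end{smallmatrix}\big)$. It has
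$\norm{H}=\norm{A}$ and $\fnorm{H}=\sqrt2\fnorm{A}$, and
\begin{equation}\label{eq:dilation}
p(H)=\begin{pmatrix}p(A^\dagger)&0\\0&p(A)\end{pmatrix}\text{ for even }p,
\qquad
p(H)=\begin{pmatrix}0&p(A)\\p(A^\dagger)&0\end{pmatrix}\text{ for odd }p.
\end{equation}

\subsection{Polynomials and Univalent Functions}

The Chebyshev polynomials have the generating functions
\begin{equation}\label{eq:cheb}
\frac{1-z^2}{1-2xz+z^2}=1+2\sum_{k\ge1}T_k(x)z^k,\qquad
\frac{z}{1-2xz+z^2}=\sum_{k\ge1}U_{k-1}(x)z^k.
\end{equation}
On $[-1,1]$ they satisfy $|T_k|\le1$, $|T_k''|\le k^4/3$, and
$|U_{k-1}(x)|\le\min\{k,(1-x^2)^{-1/2}\}$. Also $|T_k'(\pm1)|=k^2$ and
$T_{2k}(x)=T_k(2x^2-1)$; see~\cite{rivlin90}.

\begin{fact}[Bernstein's growth bound]\label{fact:growth}
If $p\in\C[x]$ has degree at most $d$, then for all $\zeta\in\C$,
\[
|p(\zeta)|\le\norm{p}_{[-1,1]}\cdot\max_{\pm}\big|\zeta\pm\sqrt{\zeta^2-1}\big|^d.
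\]
\end{fact}

This is the maximum principle for the polynomial $z^dp((z+1/z)/2)$. We also use
two classical coefficient bounds.

\begin{fact}[{\cite[Chapter~2]{duren83}}]\label{fact:univalent}
Let $\phi(z)=\sum_{k\ge1}\phi_kz^k$ be holomorphic and injective on $\D$.
\begin{enumerate}
\item[(a)] (Dieudonn\'e, Rogosinski.) If all $\phi_k$ are real, then
$|\phi_k|\le k|\phi_1|$.
\item[(b)] (Nevanlinna, Carath\'eodory.) If $\phi(\D)$ is star-shaped about $0$,
then $z\phi'(z)/\phi(z)$ has positive real part, and its Taylor coefficients
have modulus at most $2$.
\end{enumerate}
\end{fact}

\subsection{Sampling and Query Access}

We use the access model of~\cite{cglltw22}. Having $\SQ(b)$ for a vector $b$
means that we can read its entries and its norm, and draw $i$ with probability
$|b_i|^2/\norm{b}^2$. Having $\SQ(A)$ for a matrix $A$ means having this access
to each row of $A$ and to the vector of row norms. Each such operation is one
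query and takes unit time.

\emph{Two-sided access} means $\SQ(A)$ together with $\SQ(A^\dagger)$, which is
the model of~\cite{chko26}. It gives $\SQ$ access to the dilation of $A$ with
constant overhead. For Hermitian $A$ it is the same as $\SQ(A)$. For any $A$,
alias tables~\cite{vose91} provide it after $O(\nnz(A))$ pre-processing.

Fix a Hermitian matrix $H$ and a vector $b$. Our outputs take the following
form.

\begin{definition}[Atoms and descriptions]
An \emph{atom} is a vector with at most one non-zero entry. A \emph{description}
of $y$ is a scalar $\eta$ and a list of atoms $a_1,\dots,a_N$ such that
$y=\eta b+H\sum_ta_t$. Its \emph{length} is $N\ge1$ and its \emph{weight} is
$W=|\eta|\norm{b}+\sum_t\norm{Ha_t}$.
\end{definition}

The next lemma is a weighted form of the sampling routines of
Tang~\cite{tang19}.

\begin{lemma}[Using a description]\label{lem:access}
Given $\SQ(H)$, $\SQ(b)$, and a description of $y$, we can:
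\begin{enumerate}
\item[(i)] compute an entry of $y$ in $O(N)$ time;
\item[(ii)] if $y\ne0$, draw $i$ with probability $|y_i|^2/\norm{y}^2$ in
$O(NW^2/\norm{y}^2)$ expected time;
\item[(iii)] if $y\ne0$, estimate $\norm{y}^2$ to relative error $\nu\le1$, with
probability $0.9$, in $O(NW^2/(\nu^2\norm{y}^2))$ expected time;
\item[(iv)] given the entries of a vector $v$, estimate $v^\dagger y$ to error
$\gamma\norm{v}$, with probability $0.9$, in $O(N+W^2/\gamma^2)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. Write $y=\sum_tw_tf^{(t)}$, where $w_t>0$,
$\sum_tw_t=W$, and each $f^{(t)}$ is a unit vector proportional to $b$ or to a
column of $H$. After $O(N)$ setup, we can draw in constant time an index $t$
with probability $w_t/W$ and then an index $i$ with probability
$|f_i^{(t)}|^2$.

The law of $i$ is $\mu_i=\sum_tw_t|f^{(t)}_i|^2/W$, and Cauchy--Schwarz gives
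$|y_i|^2\le W^2\mu_i$. Accept $i$ with probability $|y_i|^2/(W^2\mu_i)$, which
takes $O(N)$ time to compute. A trial is accepted with probability
$\norm{y}^2/W^2$, and an accepted index has the law in (ii). Counting the trials
needed for $O(1/\nu^2)$ acceptances gives (iii). Finally,
$W\overline{v_i}/\overline{f^{(t)}_i}$ has mean $v^\dagger y$ and second moment
at most $W^2\norm{v}^2$, so averaging gives (iv).
\end{proof}

\section{Resampling a Matrix-Vector Product}

From here through Section~\ref{sec:combine}, $H$ is Hermitian with
$\norm{H}\le1\le F=\fnorm{H}$. We write $\pi_j=\norm{He_j}^2/F^2$. With $\SQ(H)$
we can draw $j\sim\pi$ and compute $\pi_j$.

\begin{definition}[Resampling]\label{def:resample}
A \emph{source} is a pair $(c,\ba)$, where $c$ is a scalar and $\ba$ is a random
atom that can be drawn in $O(1)$ time. It \emph{represents} the vector
$u=cb+H\,\E\ba$. The procedure $\Resample_M(c,\ba)$ independently draws
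$j\sim\pi$ and $M$ copies $\ba^{(1)},\dots,\ba^{(M)}$ of $\ba$. It returns the
atom
\[
a'=\frac{\tilde u_j}{\pi_j}e_j,\qquad\text{where}\qquad
\tilde u=cb+\frac1M\sum_{i=1}^MH\ba^{(i)}.
\]
\end{definition}

Only the $j$th entry of $\tilde u$ is computed, so a call takes $O(M)$ time.

\begin{lemma}[Moments of a resampled atom]\label{lem:resample}
In the notation of Definition~\ref{def:resample},
\[
\E[Ha']=Hu,\qquad
\E\norm{Ha'}^2\le F^2\Big(\norm{u}^2+\frac1M\E\norm{H\ba}^2\Big).
\]
\end{lemma}

\begin{proof}
Since $He_j=0$ whenever $\pi_j=0$, averaging over $j$ gives
\[
\E[Ha'\mid\tilde u]=H\tilde u,\qquad
\E\big[\norm{Ha'}^2\mid\tilde u\big]
=\sum_{j:\pi_j>0}\frac{|\tilde u_j|^2\norm{He_j}^2}{\pi_j}
\le F^2\norm{\tilde u}^2.
\]
The copies of $\ba$ are independent, so $\E\tilde u=u$ and
$\E\norm{\tilde u}^2\le\norm{u}^2+\E\norm{H\ba}^2/M$.
\end{proof}

\section{Properties of Faber Recurrences}

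\subsection{Deriving the Recurrence}

Let $K\supseteq[-1,1]$ be a compact subset of $\C$. Suppose that $\psi$ maps
$\D$ conformally onto $(\C\cup\{\infty\})\setminus K$, with $\psi(0)=\infty$.
Since $0\in K$, the \emph{kernel}
\[
g(z)=\frac1{\psi(z)}=\sum_{k\ge1}g_kz^k
\]
is holomorphic on $\D$. Its only zero is a simple zero at the origin. Put
$\ell(z)=zg'(z)/g(z)=\sum_{k\ge0}\ell_kz^k$, and define
\begin{align*}
R(x;z)&=\frac1{\psi(z)-x}=\frac{g(z)}{1-xg(z)}=\sum_{k\ge1}R_k(x)z^k,\\
P(x;z)&=\frac{z\,\partial_zR(x;z)}{R(x;z)}=\frac{\ell(z)}{1-xg(z)}
=\sum_{k\ge0}P_k(x)z^k.
\end{align*}
Expanding in powers of $xg$ shows that $R_k$ and $P_k$ are polynomials in $x$.
The $P_k$ are the Faber polynomials of $K$. Note that $\ell_k=P_k(0)$.

Fix a degree bound $D\ge1$. The \emph{parameters} of $K$ are numbers
\[
\Gamma=\sum_{k=1}^D|g_k|,\qquad
\Lambda\ge\max_{x\in[-1,1]}\sum_{k=1}^D|R_k(x)|^2,\qquad
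\Phi\ge\max_{0\le k\le D}\norm{P_k}_{[-1,1]}.
\]
For a polynomial $f$ of degree at most $D$, put
\[
h(z)=z^Df(\psi(z))=\sum_{k\ge0}h_kz^k,\qquad q_k(x)=[z^k]\,h(z)R(x;z).
\]
The function $h$ is holomorphic on $\D$, because the only pole of $\psi$ is a
simple pole at $0$. The $q_k$ will be the exact iterates of our recurrence. For
$K=[-1,1]$ they are the Clenshaw iterates of $f$, indexed in reverse.

\begin{lemma}[Correctness and size of the iterates]\label{lem:faber}
The following hold.
\begin{enumerate}
\item[(i)] $[z^D]\,h(z)P(x;z)=f(x)$.
\item[(ii)] $\sum_{k=1}^D|q_k(x)|^2\le\Lambda\norm{f}_K^2$ for all
$x\in[-1,1]$.
\item[(iii)] $f(x)-f(x')=(x-x')\sum_{k=1}^DP_{D-k}(x)q_k(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), by linearity we may take $f(x)=x^j$ with $0\le j\le D$. The coefficient
in question is
\[
\operatorname*{Res}_{z=0}\frac{g^{-j-1}g'}{1-xg}
=\sum_{i\ge0}x^i\operatorname*{Res}_{z=0}g^{i-j-1}g'.
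\]
For $i\ne j$, the function $g^{i-j-1}g'$ is a derivative and has residue $0$.
For $i=j$ it is $g'/g$, which has residue $1$.

For (ii), the distance from $\psi(z)$ to $K$ tends to zero as $|z|\to1$. The
maximum principle thus gives $|h|\le\norm{f}_K$ on $\D$. For $k\le D$, the
number $q_k(x)$ is also the $k$th coefficient of $h(z)\sum_{j=1}^DR_j(x)z^j$.
Parseval's identity on circles of radius tending to $1$ bounds the sum of the
squared moduli of all coefficients of this product by
$\norm{f}_K^2\sum_{j=1}^D|R_j(x)|^2$.

For (iii), multiply the identity $P(x;z)-P(x';z)=(x-x')P(x;z)R(x';z)$ by $h(z)$,
take the coefficient of $z^D$, and apply (i).
\end{proof}

\subsection{Bounding the Parameters of Two Sets}

For an interval $K=[-\rho,\rho]$ with $\rho\ge1$, we take
$\psi(z)=\frac\rho2(z+1/z)$. By~\eqref{eq:cheb}, $P_0=1$ and, for $k\ge1$,
\begin{equation}\label{eq:interval}
g(z)=\frac{2z}{\rho(1+z^2)},\qquad
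R_k(x)=\frac2\rho\,U_{k-1}(x/\rho),\qquad
P_k(x)=2T_k(x/\rho).
\end{equation}
Our algorithm uses the two sets
\[
K_1=[-\sqrt2,\sqrt2],\qquad
K_2=[-1,1]\cup\{\zeta\in\C:|\zeta|\le\tfrac14\}.
\]

\begin{lemma}[The longer interval]\label{lem:K1}
For $K_1$ we have $\Gamma\le2D$, and we may take $\Lambda=4D$ and $\Phi=2$.
\end{lemma}

\begin{proof}
Use~\eqref{eq:interval} and the bound $|U_{k-1}(x/\sqrt2)|\le\sqrt2$ for
$x\in[-1,1]$.
\end{proof}

\begin{lemma}[The interval with a disk]\label{lem:K2}
For $K_2$ we have $\Gamma\le17$, and we may take $\Lambda=4D^3$ and $\Phi=6$.
The kernel is
\begin{equation}\label{eq:g2}
g(z)=\frac{17}{4z}\Big(1+z^2-\sqrt{1+\tfrac{322}{289}z^2+z^4}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The map $J(\zeta)=\zeta+1/(16\zeta)$ takes the exterior of the disk
$|\zeta|\le\frac14$ conformally onto the complement of $[-\frac12,\frac12]$. It
takes $\pm(\frac14,1]$ onto $\pm(\frac12,\frac{17}{16}]$. Hence it takes the
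complement of $K_2$ onto the complement of $[-\frac{17}{16},\frac{17}{16}]$, and
we can define $\psi$ by
\begin{equation}\label{eq:psi2}
\psi(z)+\frac1{16\psi(z)}=\frac{17}{32}\Big(z+\frac1z\Big).
\end{equation}
For $g=1/\psi$ this reads $g^2-\frac{17}2(z+1/z)g+16=0$. The root that vanishes
at $z=0$ is~\eqref{eq:g2}. It has real coefficients, and $g_1=32/17$.

\emph{The bound on $\Gamma$.}
Since $322/289<2$, the radicand in~\eqref{eq:g2} equals
$(1-\omega z^2)(1-\bar\omega z^2)$ for some $\omega$ with $|\omega|=1$. The
coefficients of $\sqrt{1-\omega z^2}-1$ have $\ell_1$ norm
$\sum_{k\ge1}|\binom{1/2}{k}|=1$, and likewise for $\bar\omega$. This norm is
submultiplicative. So the square root in~\eqref{eq:g2}, minus $1$, has $\ell_1$
norm at most $3$. Therefore $\Gamma\le\frac{17}4(1+3)=17$.

\emph{The bound on $\Lambda$.}
For $x\in[-1,1]$, the function $R(x;\cdot)=1/(\psi-x)$ is holomorphic and
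injective on $\D$. Its coefficients are real, and $R_1(x)=g_1<2$.
Fact~\ref{fact:univalent}(a) gives $|R_k(x)|\le2k$, so
$\sum_{k=1}^D|R_k(x)|^2\le4D^3$.

\emph{The bound on $\Phi$.}
First let $x\in[-\frac14,\frac14]$. Both the interval and the disk are convex
and contain $x$, so $K_2$ is star-shaped about $x$. The image of $R(x;\cdot)$ is
$\{0\}\cup\{w\neq0:x+1/w\notin K_2\}$, which is therefore star-shaped about $0$.
Fact~\ref{fact:univalent}(b) gives $|P_k(x)|\le2$.

Now let $x$ be real with $\frac14<|x|\le1$. Put
$x'=1/(16x)\in[-\frac14,\frac14]$ and $t=\frac{16}{17}J(x)\in[-1,1]$.
By~\eqref{eq:psi2},
\[
\frac{(\psi-x)(\psi-x')}{\psi}=J(\psi)-J(x)
=\frac{17}{32}\Big(z+\frac1z-2t\Big).
\]
Taking the logarithmic derivative in $z$ and multiplying by $-z$ gives
\[
P(x;z)+P(x';z)-P(0;z)=\frac{1-z^2}{1-2tz+z^2}.
\]
By~\eqref{eq:cheb} and the first case, $|P_k(x)|\le2+2+2=6$.
\end{proof}

\subsection{Splitting a Bounded Polynomial}

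\begin{lemma}[Splitting]\label{lem:split}
Let $p\in\C[x]$ have degree at most $d$, where $d\ge1$, and let
$\norm{p}_{[-1,1]}\le1$. In $O(d^3)$ time we can compute polynomials $p_1,p_2$
of degree at most $13d$ such that
\[
p(x)=p_1(x)+xp_2(x),\qquad \norm{p_1}_{K_1}\le1,\qquad \norm{p_2}_{K_2}\le4.
\]
\end{lemma}

\begin{proof}
With $t=x^2/2$, define
\[
w(x)=\sum_{k=0}^{d-1}\binom{6d}{k}t^k(1-t)^{6d-k},\qquad
p_1=pw,\qquad p_2=\frac{p\cdot(1-w)}{x}.
\]
Since $w(0)=1$, $p_2$ is a polynomial. The identity, the degree bound, and the
running time follow directly.

For $x\in K_1$ we have $t\in[0,1]$ and
$w(x)=\Pr[\operatorname{Bin}(6d,t)<d]\in[0,1]$. So both $|pw|$ and $|p(1-w)|$
are at most $1$ on $[-1,1]$. For $1\le|x|\le\sqrt2$ we have $t\ge\frac12$, and
Hoeffding's inequality gives $w(x)\le\exp(-2(2d)^2/(6d))=e^{-4d/3}$. On this
range Fact~\ref{fact:growth} gives $|p(x)|\le(1+\sqrt2)^d$. As
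$1+\sqrt2<e^{4/3}$, we conclude that $\norm{p_1}_{K_1}\le1$.

For complex $|x|\le\frac14$ we have $|t|\le\tau:=\frac1{32}$. Using
$\binom{6d}{d+j}\le\binom{6d}{d}\binom{5d}{j}$ and $\binom{6d}{d}\le(6e)^d$,
\begin{align*}
|1-w(x)|&\le\sum_{j=0}^{5d}\binom{6d}{d+j}\tau^{d+j}(1+\tau)^{5d-j}
\le\binom{6d}{d}\tau^d(1+2\tau)^{5d}\\
&\le\Big(\frac{6e}{32}\Big(\frac{17}{16}\Big)^5\Big)^d\le0.7^d.
\end{align*}
On the same disk, Fact~\ref{fact:growth} gives
$|p(x)|\le((1+\sqrt{17})/4)^d\le1.3^d$. Hence $|xp_2(x)|\le1$ on all of $K_2$.
So $|p_2|\le4$ at the points of $K_2$ with $|x|\ge\frac14$. The maximum
principle extends this bound to the inside of the disk.
\end{proof}

\section{Evaluating Matrix Polynomials}

This section proves the upper bound.

\begin{theorem}\label{thm:main}
Let $H$ be Hermitian with $\norm{H}\le1\le F=\fnorm{H}$. Suppose we have
$\SQ(H)$ and can read the entries of $b$. Let $d\ge1$ and $0<\eps\le1$. Let
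$p\in\C[x]$, given by its coefficients, have degree at most $d$ and
$\norm{p}_{[-1,1]}\le1$. In $O(d^4F^4/\eps^2)$ time we can output a description
of a random vector $y$ such that
\[
\E y=p(H)b,\qquad \E\norm{y-p(H)b}^2\le\eps^2\norm{b}^2.
\]
The description has $\eta=p(0)$, length $O(d^2F^2/\eps^2)$, and weight $W$ with
$\E W^2=O(d^2F^2\norm{b}^2)$. Besides reading entries and $F$, the algorithm
only draws $O(d^4F^2/\eps^2)$ indices $j\sim\pi$ and computes their
probabilities $\pi_j$.
\end{theorem}

\subsection{Running One Recurrence}

\begin{mdframed}
\begin{algorithm}[Resampled Faber recurrence]\label{alg:faber}\mbox{}
\begin{description}
\item[Input:] A set $K\in\{[-1,1],K_1,K_2\}$, a polynomial $f$ of degree at most
$D$, and a batch size $s$.
\item[Setup:] Compute $g_k,h_k,\ell_k$, and $c_k=\sum_{r=1}^kg_rh_{k-r}$ for
$k\le D$. Build an alias table for the distribution $|g_r|/\Gamma$ on $r\in[D]$.
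Let $M=\lceil4\Gamma^2F^2\rceil$.
\item[Iteration:] For $k=1,\dots,D$:
\begin{enumerate}
\item Define a random atom $\ba_k$ as follows. Draw $r$ with probability
$|g_r|/\Gamma$, and draw $t\in[s]$ uniformly. Return
$\Gamma\frac{g_r}{|g_r|}a_{k-r,t}$ if $r<k$, and return $0$ otherwise.
\item Store the results $a_{k,1},\dots,a_{k,s}$ of $s$ independent calls to
$\Resample_M(c_k,\ba_k)$.
\end{enumerate}
\item[Output:] The description
$y=f(0)b+H\sum_{k=1}^D\sum_{t=1}^s\ell_{D-k}a_{k,t}/s$.
\end{description}
\end{algorithm}
\end{mdframed}

Once the run is complete, $y$ is also represented by the source $(f(0),\aout)$,
where $\aout=D\ell_{D-k}a_{k,t}$ for a uniformly random pair
$(k,t)\in[D]\times[s]$.

\begin{proposition}\label{prop:run}
Let $K$ have parameters $\Gamma,\Lambda,\Phi$, and let $s\ge4\Lambda F^2$. Put
$V=2\Phi^2\Lambda F^2\norm{f}_K^2\norm{b}^2$. Algorithm~\ref{alg:faber} runs in
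$O(DsM+D^3)$ time, and
\[
\E y=f(H)b,\qquad \E\norm{y-f(H)b}^2\le V/s,\qquad \E\norm{H\aout}^2\le DV.
\]
The last expectation is over both the run and the draw of $\aout$.
\end{proposition}

\begin{proof}
\emph{Running time.}
The coefficients of $g$ come from~\eqref{eq:interval} or~\eqref{eq:g2}. If
$f=\sum_jf_jx^j$, then $h=\sum_jf_jz^{D-j}(z/g)^j$. So the setup needs $O(D)$
operations on power series truncated to $O(D)$ terms, which take $O(D^3)$ time.
The iteration makes $Ds$ calls, each of cost $O(M)$.

\emph{One iteration.}
Let $v_k=\frac1s\sum_ta_{k,t}$. Conditioned on the first $k-1$ steps, the source
$(c_k,\ba_k)$ represents
\begin{equation}\label{eq:uk}
u_k=c_kb+\sum_{r=1}^{k-1}g_rHv_{k-r}.
\end{equation}
Define
\[
\xi_k=Hv_k-Hu_k,\qquad m_k=\E\norm{Ha_{k,1}}^2,\qquad\Sigma=\sum_{k=1}^Dm_k.
\]
These moments are finite, since the algorithm has finitely many outcomes.
Conditioned on the earlier steps, the vectors $Ha_{k,t}$ for $t\in[s]$ are
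i.i.d., and by Lemma~\ref{lem:resample} their mean is $Hu_k$. Thus $(\xi_k)$ is
a martingale difference sequence, and
\begin{equation}\label{eq:xi}
\E\norm{\xi_k}^2\le m_k/s.
\end{equation}
In particular, $\E[\xi_k^\dagger B\xi_l]=0$ for $k\ne l$ and every fixed matrix
$B$. By construction,
$\E\norm{H\ba_k}^2=\Gamma\sum_{r=1}^{k-1}|g_r|m_{k-r}$. Lemma~\ref{lem:resample}
therefore also gives
\begin{equation}\label{eq:mk}
m_k\le F^2\,\E\norm{u_k}^2+\frac{F^2\Gamma}{M}\sum_{r=1}^{k-1}|g_r|m_{k-r}.
\end{equation}

\emph{Solving the recurrence.}
Let $u(z)=\sum_{k=1}^Du_kz^k$, and define $v(z)$ and $\xi(z)$ in the same way.
We compute with formal power series modulo $z^{D+1}$. Equation~\eqref{eq:uk}
says that $u=g\,(hb+Hv)$. Since $Hv=Hu+\xi$, we have
$(I-gH)(hb+Hv)=hb+\xi$. Hence
\[
hb+Hv=(I-gH)^{-1}(hb+\xi),\qquad u=R(H;z)(hb+\xi).
\]
Lemma~\ref{lem:faber}(i) at $x=0$ gives $[z^D]\,\ell h=f(0)$. So the output is
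\[
y=[z^D]\,\ell\,(hb+Hv)=[z^D]\,P(H;z)(hb+\xi).
\]
Reading off coefficients and using Lemma~\ref{lem:faber}(i) again,
\begin{equation}\label{eq:solved}
u_k=q_k(H)b+\sum_{l=1}^{k-1}R_{k-l}(H)\xi_l,\qquad
y=f(H)b+\sum_{k=1}^DP_{D-k}(H)\xi_k.
\end{equation}
This proves $\E y=f(H)b$.

\emph{Bounding the moments.}
The spectrum of $H$ lies in $[-1,1]$. So
$\sum_{r=1}^D\norm{R_r(H)w}^2\le\Lambda\norm{w}^2$ for every vector $w$, and
Lemma~\ref{lem:faber}(ii) gives
$\sum_{k=1}^D\norm{q_k(H)b}^2\le\Lambda\norm{f}_K^2\norm{b}^2$. The cross terms
in~\eqref{eq:solved} have mean zero. Using~\eqref{eq:xi},
\begin{align*}
\sum_{k=1}^D\E\norm{u_k}^2
&=\sum_{k=1}^D\norm{q_k(H)b}^2
+\sum_{l=1}^D\sum_{r=1}^{D-l}\E\norm{R_r(H)\xi_l}^2\\
&\le\Lambda\norm{f}_K^2\norm{b}^2+\frac{\Lambda\Sigma}{s}.
\end{align*}
Now sum~\eqref{eq:mk} over $k$ to get
\[
\Sigma\le\Lambda F^2\norm{f}_K^2\norm{b}^2
+\Big(\frac{\Lambda F^2}{s}+\frac{\Gamma^2F^2}{M}\Big)\Sigma.
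\]
Each fraction is at most $\frac14$. Hence
$\Sigma\le2\Lambda F^2\norm{f}_K^2\norm{b}^2=V/\Phi^2$. Finally,
\eqref{eq:xi} and~\eqref{eq:solved} give
$\E\norm{y-f(H)b}^2\le\Phi^2\Sigma/s\le V/s$. Since $|\ell_k|=|P_k(0)|\le\Phi$,
we also have $\E\norm{H\aout}^2=D\sum_k|\ell_{D-k}|^2m_k\le DV$.
\end{proof}

\subsection{Combining the Two Recurrences}\label{sec:combine}

We evaluate the two pieces of $p$ separately. The last multiplication by $H$
also shortens the description produced by the second recurrence.

\begin{mdframed}
\begin{algorithm}[Singular value transformation]\label{alg:main}\mbox{}
\begin{description}
\item[Setup:] Let $D=13d$, and let $C\ge16$ be a sufficiently large absolute
constant. Write $p=p_1+xp_2$ as in Lemma~\ref{lem:split}.
\item[Step 1:] Run Algorithm~\ref{alg:faber} on $K_1$ and $p_1$ with batch size
$s_1=\lceil CDF^2/\eps^2\rceil$. Call its output $y_1$.
\item[Step 2:] Independently, run Algorithm~\ref{alg:faber} on $K_2$ and $p_2$
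with batch size $s_2=\lceil CD^3F^2/\eps^2\rceil$. Its output $y_2$ is
represented by a source $(p_2(0),\aout)$.
\item[Step 3:] Let $s_3=\lceil CF^2/\eps^2\rceil$ and
$M_3=\lceil D^4F^2\rceil$. Make $s_3$ independent calls to
$\Resample_{M_3}(p_2(0),\aout)$, with results $a'_1,\dots,a'_{s_3}$. Let
$y_3=H\sum_ta'_t/s_3$.
\item[Output:] The concatenated description of $y=y_1+y_3$.
\end{description}
\end{algorithm}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We analyze Algorithm~\ref{alg:main}. It is linear in $b$, so we may take
$\norm{b}=1$. By Lemmas~\ref{lem:K1}, \ref{lem:K2}, and~\ref{lem:split},
Proposition~\ref{prop:run} applies to Step~1 with $V=V_1\le32DF^2$, and to
Step~2 with $V=V_2\le4608D^3F^2$.

\emph{Error.}
In this paragraph, implied constants do not depend on $C$. For $i=1,2$, the
vector $y_i$ is unbiased for $p_i(H)b$, with mean squared error at most
$V_i/s_i=O(\eps^2/C)$. In particular $\E\norm{y_2}^2=O(1)$, since
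$\norm{p_2(H)}\le4$. Conditioning on Step~2 and applying
Lemma~\ref{lem:resample}, we find that $y_3$ has conditional mean $Hy_2$, and
that
\begin{equation}\label{eq:last}
\E\norm{Ha'_t}^2\le F^2\Big(\E\norm{y_2}^2+\frac{DV_2}{M_3}\Big)=O(F^2).
\end{equation}
So $\E y_3=Hp_2(H)b$. Since $\norm{H}\le1$,
\[
\E\norm{y_3-Hp_2(H)b}^2
\le\frac{\E\norm{Ha'_1}^2}{s_3}+\E\norm{y_2-p_2(H)b}^2=O(\eps^2/C).
\]
Hence $y$ is unbiased for $p(H)b$ with mean squared error $O(\eps^2/C)$. We fix
$C$ so that this is at most $\eps^2$.

\emph{Running time.}
The setups take $O(D^3)$ time. The calls to $\Resample$ cost the following.
\begin{center}
\begin{tabular}{c|c|c}
Step & Number of calls & Time per call\\ \hline
1 & $Ds_1=O(D^2F^2/\eps^2)$ & $O(D^2F^2)$\\
2 & $Ds_2=O(D^4F^2/\eps^2)$ & $O(F^2)$\\
3 & $s_3=O(F^2/\eps^2)$ & $O(D^4F^2)$
\end{tabular}
\end{center}
Each step takes $O(D^4F^4/\eps^2)$ time. Each call draws one index from $\pi$.

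\emph{The description.}
It has $\eta=p_1(0)=p(0)$ and length $Ds_1+s_3=O(d^2F^2/\eps^2)$. The weight of
the atoms from Step~1 equals the mean of $\norm{H\aout}$ for that step's source,
conditioned on the run. By Jensen's inequality, its second moment is at most
$DV_1=O(d^2F^2)$. In the same way, \eqref{eq:last} bounds the second moment of
the weight from Step~3 by $O(F^2)$. Since $|\eta|\le1$, we get
$\E W^2=O(d^2F^2)$.
\end{proof}

\begin{corollary}[Access to the output]\label{cor:access}
In the setting of Theorem~\ref{thm:main}, suppose we also have $\SQ(b)$. In
$O(d^4F^4/\eps^2)$ time we can describe a vector $y$ such that, with probability
at least $0.9$, we have $\norm{y-p(H)b}\le\eps\norm{b}$ and
Lemma~\ref{lem:access} applies with $N=O(d^2F^2/\eps^2)$ and $W=O(dF\norm{b})$.
In particular, an entry of $y$, or an estimate of $v^\dagger y$ to error
$\eps\norm{v}\norm{b}$, takes $O(d^2F^2/\eps^2)$ time. A sample takes
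$O(d^4F^4\norm{b}^2/(\eps^2\norm{y}^2))$ expected time.
\end{corollary}

\begin{proof}
Run Theorem~\ref{thm:main} with accuracy $\eps/5$, and apply Markov's inequality
to the squared error and to $W^2$.
\end{proof}

More generally, running with accuracy $\eps\sqrt\delta$ gives error at most
$\eps\norm{b}$ with probability $1-\delta$. This multiplies the time by
$1/\delta$.

\subsection{Extending to Rectangular Matrices}

\begin{corollary}\label{cor:rect}
Suppose we have two-sided access to $A\in\C^{m\times n}$, with
$\norm{A}\le1\le F=\fnorm{A}$, and $p$ is even or odd. Then
Theorem~\ref{thm:main} and Corollary~\ref{cor:access} hold for $p(A)b$. The
output is $Av$ for odd $p$ and $p(0)b+A^\dagger v$ for even $p$, where $v$ is
sparse.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the dilation of $A$ and the vector $(0,b)$. Keep
the block of the output indicated by~\eqref{eq:dilation}. Each atom contributes
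to only one block, so this does not increase the error, length, or weight.
\end{proof}

The algorithms in~\cite[Section~9]{bt24} access the matrix only through
$\SQ(A^\dagger)$, which does not provide the row norms of $A$. They compute
$p(A)b$ for odd $p$ and $p(A^\dagger)b$ for even $p$. We cover this case by
first sampling columns, as they do.

\begin{proposition}[One-sided access]\label{prop:one-sided}
Suppose we have $\SQ(A^\dagger)$ and can read the entries of $b$, where
$\norm{A}=1$ and $\fnorm{A}=F$. Let $p$, $d$, and $\eps$ be as in
Theorem~\ref{thm:main}. In $O(d^8F^4\log(2F)/\eps^4)$ time we can find a vector
$v$ with $O(d^2F^2/\eps^2)$ non-zero entries such that, with probability at
least $0.9$,
\[
\norm{Av-p(A)b}\le\eps\norm{b}\ \text{ if $p$ is odd},\qquad
\norm{p(0)b+Av-p(A^\dagger)b}\le\eps\norm{b}\ \text{ if $p$ is even}.
\]
\end{proposition}

\begin{proof}
Let $H$ be the dilation of $A$. Put $b'=(0,b)$ for odd $p$ and $b'=(b,0)$ for
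even $p$. In both cases the target is the top block of $p(H)b'$.

Let $r=\lceil C'd^4F^2\log(2F)/\eps^2\rceil$ for a large constant $C'$. Let $S$
have $r$ independent columns, each equal to $Fe_j/(\sqrt r\norm{Ae_j})$ with
probability $\norm{Ae_j}^2/F^2$. By the approximate matrix product
bound~\cite[Section~5.2]{bt24}, for $0<\gamma\le1$, a sufficiently large
constant times $F^2\log(2F)/\gamma^2$ columns ensure that
$\norm{ASS^\dagger A^\dagger-AA^\dagger}\le\gamma$ with probability $0.99$.
Taking $\gamma=d^{-2}$, with probability $0.99$ we have
$\norm{AS}\le\rho:=\sqrt{1+d^{-2}}$. Fact~\ref{fact:growth} gives
$\norm{p}_{[-\rho,\rho]}\le(\rho+1/d)^d\le e$.

Let $\tilde H$ be the dilation of $AS$, and let
$L=\operatorname{diag}(I,S^\dagger)$. Then
\[
\Delta:=\tilde HL-LH=\begin{pmatrix}0&A(SS^\dagger-I)\\0&0\end{pmatrix}.
\]
For every fixed $u$, the variance computation of Lemma~\ref{lem:resample} gives
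$\E\norm{\Delta u}^2\le F^2\norm{u}^2/r$. Apply Lemma~\ref{lem:faber}(iii) with
$K=[-\rho,\rho]$, $f=p$, and $D=d$. Substitute left multiplication by $\tilde H$
for $x$ and right multiplication by $H$ for $x'$. These operations commute, and
applying the identity to $L$ gives
\[
p(\tilde H)Lb'-Lp(H)b'=\sum_{k=1}^dP_{d-k}(\tilde H)\,\Delta\,q_k(H)b'.
\]
When $\norm{AS}\le\rho$, equation~\eqref{eq:interval} bounds the norm of this
vector by $2\sum_k\norm{\Delta q_k(H)b'}$. The vectors $q_k(H)b'$ do not depend
on $S$, and we may take $\Lambda=4d^3$. By Cauchy--Schwarz and
Lemma~\ref{lem:faber}(ii), the last sum has expectation
$O(d^2F\norm{b}/\sqrt r)$. Also $\E\norm{Lb'}^2\le\norm{b}^2$. So with
probability at least $0.97$, we have $\norm{AS}\le\rho$,
$\norm{Lb'}\le10\norm{b}$, and the top block of $p(\tilde H)Lb'$ is within
$\eps\norm{b}/2$ of the target.

Now apply Theorem~\ref{thm:main} to the matrix $\tilde H/\rho$, the vector
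$Lb'$, and the polynomial $p(\rho x)/e$, with accuracy a small constant times
$\eps$. Multiply the top block of the output by $e$. This has the required form,
and by Markov's inequality it has the required error. All columns of $AS$ have
norm $F/\sqrt r$. We can thus sample a row of $AS$ by its squared norm by
choosing a uniform column and sampling within it. Computing a row norm takes
$O(r)$ time. The algorithm needs $O(d^4F^2/\eps^2)$ row norms, which gives the
stated running time.
\end{proof}

\section{A Matching Lower Bound}

We define the task without fixing an output format. An \emph{entry algorithm}
receives $\SQ(H)$, $\SQ(b)$, a random seed, and an index $i$, and returns a
number $y_i$. The seed also supplies the randomness of the sampling queries.
Fixing the input and the seed, and letting $i$ vary, defines a vector $y$. The
algorithm is \emph{$\eps$-accurate} on an input if
$\norm{y-p(H)b}\le\eps\norm{b}$ with probability at least $0.9$ over the seed.

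Building a description and then reading an entry from it is an entry algorithm.
By Corollary~\ref{cor:access}, $O(d^4F^4/\eps^2)$ queries suffice.

\begin{theorem}\label{thm:lower}
There is an absolute constant $\eps_0>0$ with the following property. Let
$d\ge2$, $F\ge\sqrt2$, $0<\eps\le\eps_0$, and $p=T_{2\lfloor d/2\rfloor}$.
Suppose an entry algorithm is $\eps$-accurate for all real symmetric $H$ with
$\norm{H}=1$ and $\fnorm{H}\le F$, and all unit vectors $b$. Then it makes
$\Omega(d^4F^4/\eps^2)$ queries in the worst case.
\end{theorem}

\begin{proof}
\emph{The instance.}
Put
\[
k=\lfloor d/2\rfloor,\qquad\sigma=\frac1{2k},\qquad
m=\lfloor2k^2(F^2-1)\rfloor,\qquad n=\lfloor10^{-4}m/\eps^2\rfloor.
\]
Then $m\ge2$ and $m=\Omega(d^2F^2)$. For small enough $\eps_0$, we have
$n\ge200m$ and $mn=\Omega(d^4F^4/\eps^2)$. Let $X\in\{\pm1\}^{m\times n}$ be
uniformly random, and let $A=\sigma X/\sqrt n$. Let $H$ be the direct sum of the
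dilation of $A$ with the $1\times1$ matrix $(1)$. Then
$\fnorm{H}^2=1+2\sigma^2m\le F^2$. Let $b$ equal $b_0=(1,\dots,1)/\sqrt m$ on
the first $m$ coordinates and zero elsewhere.

Write $Y=XX^\top/n-I$, so that $AA^\top=\sigma^2(I+Y)$. The columns of $X$ are
independent, isotropic, and subgaussian. So there is an absolute constant $C_0$
such that $\norm{Y}\le C_0\sqrt{m/n}$ with probability at least
$0.99$~\cite[Theorem~4.6.1]{vershynin18}. Call such an $X$ \emph{good}. For
small enough $\eps_0$, a good $X$ has $\norm{Y}^2\le\eps\le1$. It then has
$\norm{A}^2\le2\sigma^2\le\frac12$, so $\norm{H}=1$.

\emph{An entry reveals a sum of signs.}
We have $p(x)=q(x^2)$ for $q(t)=T_k(2t-1)$. Here $|q'(0)|=2k^2$, and
$|q''|\le\frac43k^4$ on $[0,1]$. So $\alpha:=\sigma^2q'(\sigma^2)$ satisfies
\[
|\alpha|\ge\sigma^2\big(2k^2-\tfrac43k^4\sigma^2\big)=\tfrac5{12}.
\]
For good $X$, Taylor's theorem at each eigenvalue of $Y$ gives
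\[
\norm{q(AA^\top)-q(\sigma^2)I-\alpha Y}
\le\tfrac23k^4\sigma^4\norm{Y}^2\le\eps/24.
\]
The first $m$ coordinates of $p(H)b$ form the vector $q(AA^\top)b_0$. Define
$\hat y\in\C^m$ by $\hat y_i=(y_i-q(\sigma^2)/\sqrt m)/\alpha$. If $X$ is good
and $\norm{y-p(H)b}\le\eps$, then
\[
\norm{\hat y-Yb_0}\le\tfrac{12}5\cdot\tfrac{25}{24}\,\eps=\tfrac52\eps.
\]
In that case, $|\hat y_i-(Yb_0)_i|\le25\eps/\sqrt m$ for at least $99\%$ of the
indices $i\in[m]$. The diagonal of $Y$ is zero, so
\[
(Yb_0)_i=\frac{Z_i}{n\sqrt m},\qquad\text{where}\qquad
Z_i=\sum_{l\ne i}\sum_{j=1}^nX_{ij}X_{lj}.
\]
Draw $i\in[m]$ uniformly, independently of $X$ and the seed. We have shown that
one run of the algorithm yields an estimate of $Z_i$ with error at most
$25\eps n$, with probability at least $0.88$.

\emph{Few queries cannot estimate the sum.}
Suppose the algorithm makes at most $mn/4$ queries on every good $X$. On other
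inputs, stop it after that many queries. The magnitudes of the entries of $H$ do
not depend on $X$. Hence norm and sampling queries reveal nothing about $X$, and
an entry query reveals at most one sign.

Condition on $i$, the seed, the answers to all queries, and the whole $i$th row
of $X$. The estimate is now fixed, and the unrevealed signs are independent and
uniform. So $Z_i$ is a constant plus a sum of $N_0$ independent signs, where
$N_0\ge(m-1)n-mn/4\ge mn/4$. The values of this sum are spaced $2$ apart, and
each has probability at most $N_0^{-1/2}$. The estimate is therefore within
$25\eps n$ of $Z_i$ with probability at most
\[
\frac{25\eps n+1}{\sqrt{mn/4}}
=50\eps\sqrt{\frac nm}+\frac2{\sqrt{mn}}\le0.5+0.1<0.88.
\]
This is a contradiction, so more than $mn/4$ queries are needed.
\end{proof}

\section{Dequantizing Specific Algorithms}

In this section $\norm{A}=1$, $F=\fnorm{A}$, and $0<\eps\le\frac14$. We assume
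two-sided access to $A$ and $\SQ(b)$, both of which are available after
linear-time pre-processing. As in~\cite{bt24}, we regard the coefficients of the
following polynomials as given.

\begin{fact}[{\cite[Lemmas~29, 40, and~57]{gslw19}}; see also
{\cite[Section~10]{bt24}}]\label{fact:polys}
Let $0<\gamma\le\frac14$.
\begin{enumerate}
\item[(a)] For $0<\sigma\le1$, there is an even polynomial
$\rect_{\sigma,\gamma}$ of degree $O(\log(1/\gamma)/\sigma)$ with modulus at
most $1$ on $[-1,1]$. Its values lie in $[1-\gamma,1]$ for $|x|\le5\sigma/6$,
and in $[0,\gamma]$ for $\sigma\le|x|\le1$.
\item[(b)] For $\kappa>1$, there is an odd polynomial
$\operatorname{inv}_{\kappa,\gamma}$ within $\gamma$ of $1/x$ for
$1/\kappa\le|x|\le1$. Its degree and its maximum modulus on $[-1,1]$ are both
$O(\kappa\log(\kappa/\gamma))$.
\item[(c)] For $t\ge1$, there is a polynomial of degree $O(t+\log(1/\gamma))$
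within $\gamma$ of $e^{\mathrm{i}tx}$ on $[-1,1]$.
\end{enumerate}
\end{fact}

\subsection{Recommendation Systems, Regression, and Hamiltonian Simulation}

\begin{corollary}\label{cor:apps}
With probability at least $0.9$, we can describe:
\begin{enumerate}
\item[(a)] row $i$ of the thresholded matrix $A(I-\rect_{\sigma,\eps}(A))$ to
error $\eps\norm{A_{i,*}}$, in $\Ot(F^4/(\sigma^4\eps^2))$ time;
\item[(b)] the vector $\operatorname{inv}_{\kappa,\eps}(A^\dagger)b$ to error
$\eps\kappa\norm{b}$, in $\Ot(\kappa^4F^4/\eps^2)$ time;
\item[(c)] for Hermitian $A$ and $t\ge1$, the vector $e^{\mathrm{i}At}b$ to
error $\eps\norm{b}$, in $O((t+\log(1/\eps))^4F^4/\eps^2)$ time.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Corollary~\ref{cor:rect} to the polynomial
$(1-\rect_{\sigma,\eps})/2$ and the vector $A_{i,*}^\dagger$, with accuracy
$\eps/2$. For (b), divide $\operatorname{inv}_{\kappa,\eps}$ by its bound
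$B=O(\kappa\log(\kappa/\eps))$. Then apply Corollary~\ref{cor:rect} to
$A^\dagger$ with accuracy $\eps\kappa/B$. For (c), apply
Corollary~\ref{cor:access} with accuracy $\eps/4$ to half the polynomial of
Fact~\ref{fact:polys}(c), taking $\gamma=\eps/2$. In each case, rescale the
output.
\end{proof}

\subsection{Consistent Linear Systems}

Using Corollary~\ref{cor:apps}(b) to obtain error relative to $\norm{A^+b}$
could cost a further factor of $\kappa^2$. We avoid this by projecting onto the
kernel of an augmented matrix. The reduction adapts an idea from Dalzell's
quantum linear system solver~\cite{dalzell24}.

\begin{corollary}\label{cor:linsys}
Suppose $\norm{A^+}\le\kappa$ for a known $\kappa$, and $b\ne0$ is in the range
of $A$. In $\Ot(\kappa^4F^4/\eps^2)$ time we can find a vector $v$ with
$\Ot(\kappa^2F^2/\eps^2)$ non-zero entries such that, with probability at least
$0.9$,
\[
\norm{A^\dagger v-A^+b}\le\eps\norm{A^+b}.
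\]
\end{corollary}

\begin{proof}
Scale so that $\norm{b}=1$, and put $x^*=A^+b$. Then
$1\le\norm{x^*}\le\kappa$. For $\tau\ge1$, let
$G=[\,A\ \ {-b/\tau}\,]\in\C^{m\times(n+1)}$. Its sampling distributions are
mixtures of ones we can already sample, so we have two-sided access to $G$.

The matrix $GG^\dagger=AA^\dagger+bb^\dagger/\tau^2$ has the same range as
$AA^\dagger$. Hence the non-zero singular values of $G$ lie in
$[1/\kappa,\sqrt2]$. The kernel of $G$ is the orthogonal sum of
$\ker A\times\{0\}$ and the span of $(x^*,\tau)$. So the projection of $e_{n+1}$
onto this kernel is
\[
\theta\cdot(x^*/\tau,\,1),\qquad\text{where}\qquad
\theta=\frac{\tau^2}{\tau^2+\norm{x^*}^2}.
\]

Let $\beta=\eps/20$. Applying $\rect_{1/(\sqrt2\kappa),\,\beta/2}$ to $G/\sqrt2$
gives a matrix within $\beta/2$ of the projector onto $\ker G$. The dilation of
$G/\sqrt2$ has norm at most $1$ and Frobenius norm in $[1,\sqrt2F]$. By
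Theorem~\ref{thm:main} and Markov's inequality, in $\Ot(\kappa^4F^4/\eps^2)$
time we obtain
\[
y=\eta e_{n+1}+G^\dagger v'\qquad\text{with}\qquad
\norm{y-\theta\cdot(x^*/\tau,1)}\le\beta,
\]
except with probability $0.1/(2+\log_2\kappa)$. The vector $v'$ has
$\Ot(\kappa^2F^2/\eps^2)$ non-zero entries.

Do this for $\tau=1,2,4,\dots,2^{\lceil\log_2\kappa\rceil}$, stopping as soon as
$|y_{n+1}|\ge\frac25$. With probability at least $0.9$, every run meets its
error bound. Once $\tau\ge\norm{x^*}$ we have $\theta\ge\frac12$, so the process
then stops with $\tau\le2\norm{x^*}$. Output $v=\tau v'/y_{n+1}$. The first $n$
coordinates of $y$ form the vector $A^\dagger v'$. Therefore
\begin{align*}
\norm{A^\dagger v-x^*}
&=\frac{\norm{\tau(A^\dagger v'-\theta x^*/\tau)-(y_{n+1}-\theta)x^*}}{|y_{n+1}|}\\
&\le\tfrac52\beta\big(\tau+\norm{x^*}\big)\le\eps\norm{x^*}.\qedhere
\end{align*}
\end{proof}

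\begin{thebibliography}{CHKO26}

\bibitem[BT24]{bt24}
A.~Bakshi and E.~Tang.
An improved classical singular value transformation for quantum machine learning.
\emph{SODA}, 2024. arXiv:2303.01492.

\bibitem[CGL+22]{cglltw22}
N.-H.~Chia, A.~Gily\'en, T.~Li, H.-H.~Lin, E.~Tang, and C.~Wang.
Sampling-based sublinear low-rank matrix arithmetic framework for dequantizing
quantum machine learning. \emph{J. ACM}, 2022. arXiv:1910.06151.

\bibitem[CHKO26]{chko26}
S.~Chakrabarti, D.~Herman, J.~L.~Kim, and G.~Ozgul.
The quartic gap between quantum and dequantized algorithms for linear algebra is
tight. arXiv:2610.42069, 2026.

\bibitem[CKR+25]{ckr25}
T.~Chen, J.~L.~Kim, A.~Ray, S.~Chakrabarti, D.~Herman, and N.~Kumar.
A simple analysis of a quantum-inspired algorithm for solving low-rank linear
systems. arXiv:2508.13108, 2025.

\bibitem[Dal24]{dalzell24}
A.~M.~Dalzell.
A shortcut to an optimal quantum linear system solver. arXiv:2406.12086, 2024.

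\bibitem[Dur83]{duren83}
P.~L.~Duren. \emph{Univalent Functions}. Springer, 1983.

\bibitem[ENV85]{env85}
M.~Eiermann, W.~Niethammer, and R.~S.~Varga.
A study of semiiterative methods for nonsymmetric systems of linear equations.
\emph{Numer. Math.} 47, 1985.

\bibitem[FKV04]{fkv04}
A.~Frieze, R.~Kannan, and S.~Vempala.
Fast Monte-Carlo algorithms for finding low-rank approximations.
\emph{J. ACM} 51, 2004.

\bibitem[GSLW19]{gslw19}
A.~Gily\'en, Y.~Su, G.~H.~Low, and N.~Wiebe.
Quantum singular value transformation and beyond: exponential improvements for
quantum matrix arithmetics. \emph{STOC}, 2019. Numbering follows
arXiv:1806.01838.

\bibitem[GST22]{gst22}
A.~Gily\'en, Z.~Song, and E.~Tang.
An improved quantum-inspired algorithm for linear regression.
\emph{Quantum} 6, 2022.

\bibitem[LW17]{lw17}
L.-H.~Lim and J.~Weare.
Fast randomized iteration: diffusion Monte Carlo through the lens of numerical
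linear algebra. \emph{SIAM Review} 59, 2017.

\bibitem[MN01]{mn01}
I.~Moret and P.~Novati.
The computation of functions of matrices by truncated Faber series.
\emph{Numer. Funct. Anal. Optim.} 22, 2001.

\bibitem[MS25]{ms25}
N.~S.~Mande and C.~Shao.
Lower bounds for quantum-inspired classical algorithms via communication
complexity. \emph{Quantum}, 2025. arXiv:2402.15686.

\bibitem[Riv90]{rivlin90}
T.~J.~Rivlin. \emph{Chebyshev Polynomials}, second edition. Wiley, 1990.

\bibitem[SM22]{sm22}
C.~Shao and A.~Montanaro.
Faster quantum-inspired algorithms for solving linear systems.
\emph{ACM Trans. Quantum Comput.} 3, 2022.

\bibitem[Tan19]{tang19}
E.~Tang.
A quantum-inspired classical algorithm for recommendation systems.
\emph{STOC}, 2019.

\bibitem[Ver18]{vershynin18}
R.~Vershynin. \emph{High-Dimensional Probability}.
Cambridge University Press, 2018.

\bibitem[Vos91]{vose91}
M.~D.~Vose.
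A linear algorithm for generating random numbers with a given distribution.
\emph{IEEE Trans. Softw. Eng.} 17, 1991.

\end{thebibliography}
\end{document}
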